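# Incremental Reachability Needs Nearly Log-Squared Update Time Even with Almost Linear Query Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ edge insertions and only $q$ reachability queries, starting from the empty graph on $n$ vertices, require $\Omega\big(n(\log q/\log w)^2\big)$ probes to $w$-bit cells. The bound holds for Las Vegas data structures and acyclic graphs of constant depth. For $w=\Theta(\log n)$, amortized insertion time $o((\log n/\log\log n)^2)$ therefore forces query time $n^{1-o(1)}$. For super-logarithmic insertion time, the best previous query lower bounds were $\tilde\Omega(\log^{3/2}n)$, by Larsen and Yu, and $\Omega((\log n/\log\log n)^2)$, by Ko. The proof combines cell sampling with a three-party discrepancy argument.

## 1. Introduction

In *incremental reachability* we maintain a directed graph on $n$ vertices under edge insertions and answer queries "is there a path from $s$ to $t$?" We work in the cell-probe model [Yao81] with $w$-bit cells. We write $t_u$ for the update time and $t_q$ for the query time. Logarithms are base 2.

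### Previous results

Larsen and Yu [LY23] proved the first super-logarithmic lower bound for this problem. For worst-case update time and expected query time, they showed
$$t_q=\Omega\big(\log^{3/2}n/\log^2(t_uw)\big).$$
Building on [Ko26a], Ko [Ko26b] improved this, for $w=\Theta(\log n)$, to
$$t_q=\Omega\big((\log n/\log(t_uw))^2\big).\tag{1}$$
Ko [Ko26c] then extended (1) to small constant error and to update time amortized after a free initial graph. That paper also proves an $\Omega((\log n/\log\log n)^2)$ bound per operation for sequences in which every insertion is followed by a query.

These bounds put no constraint on $t_u$ once $t_q\ge\log^2n$. For slower queries, the best bounds we know of are due to Pătraşcu and Thorup [PT11] and hold already for undirected connectivity. For $w=\Theta(\log n)$, they show that $t_q\ge n^{1-o(1)}$ in two cases:

- insertions take worst-case time $o(\log n/\log\log n)$;
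- deletions are also allowed, and updates take amortized time $o(\log n)$.

So the known bounds allowed a data structure with $t_u=O(\log n)$ and $t_q=O(\log^2n)$.

### New results

**Theorem 1.** There are absolute constants $c_0,c_1>0$ such that the following holds. Let $n\ge4$, $w\ge\log n$ and $w^{c_1}\le q\le n$. There is a distribution on sequences of at most $n$ insertions and at most $q$ queries, starting from the empty graph on $n$ vertices, on which every Las Vegas data structure for incremental reachability makes at least
$$c_0\,n\left(\frac{\log q}{\log w}\right)^2$$
probes in expectation. The graph has six layers, every edge goes from one layer to the next, and every query goes from the first layer to the last.

A data structure has *amortized times* $t_u,t_q\ge1$ if any $m$ updates and $q$ queries, starting from the empty graph, cost at most $mt_u+qt_q$ expected probes. Worst-case bounds are a special case.

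**Corollary 2.** Let $w\ge\log n$. Every Las Vegas data structure for incremental reachability in directed acyclic graphs, with amortized times $t_u$ and $t_q\le n$, satisfies
$$t_u=\Omega\left(\left(\frac{\log(n/t_q)}{\log w}\right)^2\right),\qquad\text{equivalently}\qquad t_q\ge\frac{n}{w^{O(\sqrt{t_u})}}.\tag{2}$$
In particular, for $w=\log^{O(1)}n$,
$$t_u=o\big((\log n/\log\log n)^2\big)\quad\Longrightarrow\quad t_q\ge n^{1-o(1)}.$$

Under the same hypothesis on $t_u$, the bound (1) gives only $t_q=\Omega((\log n/\log\log n)^2)$. Corollary 2 raises this from polylogarithmic to almost linear. For graphs with $O(n)$ edges the new query bound is optimal up to $n^{o(1)}$, since graph search has $t_u=O(1)$ and $t_q=O(n)$.

Compared with [PT11], Corollary 2 squares the insert-only threshold for directed reachability and allows amortization. Section 6 gives the same bound for distances, cycle detection and bipartite matching.

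**Scope.** Corollary 2 implies Ko's bound $\max(t_u,t_q)=\Omega((\log n/\log\log n)^2)$ for zero-error data structures, but it does not raise that value. It shows that the insertions alone must pay this much whenever $t_q\le n^{1-\varepsilon}$. For larger $t_u$, (1) remains the best bound. Like [LY23] and [Ko26b], we require zero error.

### The idea

As in [PT11], a large batch of insertions followed by a few queries acts as one large test. We apply the chronogram method [FS89] and cell sampling [PTW10, Lar12] to this test.

The usual obstacle is that a simulation cannot distinguish a cell that was written but not sampled from a cell that was never written. The simulations of [PT11] spend at least a constant number of bits per probed cell to separate written cells from unwritten ones. An insertion carries only $O(\log n)$ bits, so this stops working at $t_u\approx\log n$. The arguments of [LWY20] lose a factor of about $\sqrt{\log n}$. Those of [Ko26a, Ko26b] treat a single query whose simulation succeeds with probability $n^{-o(1)}$, whereas the simulation of a batch succeeds with exponentially small probability.

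We use three consecutive time intervals: an old window, a middle window and the test. Once the sampled cells are fixed, correctness of the simulation is a conjunction of three conditions, **each involving the inputs of only two intervals**. Such a conjunction is a cylinder intersection. The Cauchy–Schwarz argument of Babai, Nisan and Szegedy [BNS92] removes these conditions however complicated they are, so we never pay to verify them. To handle biased answers we use products of centered indicators, as in [LY23].

The proof of Theorem 1 is self-contained.

## 2. The model

The memory has $2^w$ cells of $w$ bits. Its initial contents are arbitrary but independent of the operations. A probe reads one cell and may overwrite it. Operations communicate only through the memory, queries may write, and computation is free. A Las Vegas data structure may use randomness but always answers correctly.

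We consider finitely many operation sequences, all with the same pattern of insertions and queries. By averaging, we can fix the random choices so that the data structure is correct on all these sequences and its expected cost on our hard distribution does not increase.

From now on the data structure is deterministic. Each operation is a finite decision tree determined by its arguments and its position in the sequence. It can be run from any memory state, although its answer may then be meaningless.

## 3. The hard distribution

Write $[m]=\{1,\dots,m\}$. Set
$$\gamma=3w,\qquad D=2\gamma^5,\qquad B=512\gamma^2D^4,\qquad \beta=3\gamma^3B^2.$$
Then $\log\beta=\Theta(\log\gamma)=\Theta(\log w)$. Let $k\ge1$ and $1\le\ell\le w$ be integers, chosen in Section 4, and set
$$K=k\ell,\qquad P=\gamma^2\ell B^2,\qquad R=2\beta^{\ell+1}.$$
Note that $\gamma+2P\le\beta$.

### 3.1 Runs

There are three kinds of objects.

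- A *vector* is an element $x\in[B]^K$.
- A *table* is a function $a:[\gamma]^2\times[K]\times[B]^2\to[D]$. It has $Pk$ entries.
- A *test* is a triple $y=(z,b,v)$ with $z\in\{0,\dots,\beta^\ell-1\}$, $b\in[B]^K$ and $v\in[D]^K$.

A *run* has $R$ rounds. Round $\tau$ consists of the following steps, in order.

1. If $\tau>R/2$, a test is performed.
2. A vector $x_\tau$ is revealed.
3. The next $k$ table entries are revealed. Table $a_j$ is revealed, in a fixed order, during rounds $(j-1)P+1,\dots,jP$.

Consider a test $(z,b,v)$ in round $\tau$ and a *level* $i\in[\ell]$. Put
$$N=\beta^i,\qquad \sigma=\sigma_i(z)=1+(z\bmod N),\qquad j_0=\lfloor(\tau-\gamma N-1)/P\rfloor.$$
At level $i$ the test *selects* the table $a_{j_0+1-\sigma}$ and the $\gamma$ vectors $x_{\tau-\gamma(\sigma-1)-g}$, $g\in[\gamma]$.

The pair $(\tau,i)$ defines two windows of rounds:
$$\text{old window }[\tau-\beta N,\ \tau-\gamma N-1],\qquad \text{middle window }[\tau-\gamma N,\ \tau-1].$$
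Both lie inside the run because $\tau>\beta^{\ell+1}$.

**Fact A.** As $(\sigma,g)$ ranges over $[N]\times[\gamma]$, the level-$i$ vectors are exactly the vectors of the middle window, each appearing once. The $N$ level-$i$ tables have distinct indices and are revealed entirely within the old window.

Indeed, these tables occupy rounds $(j_0-N)P+1,\dots,j_0P$. We have $j_0P\le\tau-\gamma N-1$ and $(j_0-N)P\ge\tau-\gamma N-P-NP\ge\tau-\beta N$.

The test is *negative* if
$$a(f,g,c,x[c],b[c])\ne v[c]$$
for every selected table $a$, every selected vector $x$, and all $f,g\in[\gamma]$ and $c\in[K]$. Here $a$ and $x$ may come from different levels.

In the **hard distribution**, all vectors, all table entries, and the components $z,b$ of all tests are independent and uniform. The component $v$ is uniform among the choices that make its test negative.

Each $v[c]$ has at most $\ell\cdot\gamma\ell\cdot\gamma^2\le D/2$ forbidden values. So the distribution is well defined, and we have:

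**Fact B.** Given the past and $z$, the hard distribution gives each pair $(b,v)$ at most $2^K$ times its uniform probability.

### 3.2 The graph

Split $[K]$ into blocks $I_1,\dots,I_k$ of size $\ell$. Two fixed gadgets let a single edge specify a whole block of coordinates.

A *left gadget* has:

- vertices $\mathrm{row}(c,\xi)$ for $c\in[K]$ and $\xi\in[B]$;
- vertices $\mathrm{in}(e,x')$ for $e\in[k]$ and $x'\in[B]^{I_e}$;
- edges $\mathrm{in}(e,x')\to\mathrm{row}(c,x'[c])$ for $c\in I_e$.

A *right gadget* has:

- vertices $\mathrm{col}(j,f,g,c,\eta,\theta)$ for $j\in[R]$, $f,g\in[\gamma]$, $c\in[K]$, $\eta\in[B]$ and $\theta\in[D]$;
- vertices $\mathrm{out}(\tau,z,e,b',v')$ for $R/2<\tau\le R$, all $z$, $e\in[k]$, $b'\in[B]^{I_e}$ and $v'\in[D]^{I_e}$;
- edges $\mathrm{col}(j,f,g,c,b'[c],v'[c])\to\mathrm{out}(\tau,z,e,b',v')$ for every table index $j$ selected by $(\tau,z)$, all $f,g$, and all $c\in I_e$.

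A run uses one left gadget, one right gadget, and fresh vertices $s_\tau,t_\tau$ for $\tau\in[R]$. Its steps are implemented as follows.

- **Vector $x_\tau$.** Insert the $k$ edges $s_\tau\to\mathrm{in}(e,x_\tau|_{I_e})$.
- **Entry $a_j(f,g,c,\xi,\eta)=\theta$.** Insert the edge $\mathrm{row}(c,\xi)\to\mathrm{col}(j,f,g,c,\eta,\theta)$.
- **Test $(z,b,v)$.** Insert the $k$ edges $\mathrm{out}(\tau,z,e,b|_{I_e},v|_{I_e})\to t_\tau$. Then query $(s_r,t_\tau)$ for each selected vector $x_r$. We keep repetitions, so there are exactly $\gamma\ell$ queries.

Let $L=\beta^{6\ell}$. A left and a right gadget together have at most $kL$ vertices and edges in total. Indeed, there are at most $R\beta^\ell k(BD)^\ell\le2k\beta^{3\ell+1}$ out-vertices, each of in-degree at most $\gamma^2\ell^2<\beta$. All remaining vertices and edges number at most $4k\beta^{\ell+2}$.

The **full sequence** first inserts the edges of $L$ left gadgets and $L$ right gadgets. It then performs an independent run for each of the $L^2$ pairs of a left and a right gadget. This reuse pays for building the gadgets. The sequence has
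$$\text{at most }4kRL^2\text{ vertices},\quad\text{at most }4kRL^2\text{ insertions},\quad\text{at most }\gamma\ell RL^2\text{ queries}.\tag{3}$$

**Fact C.** For arbitrary vectors, tables and tests, all queries of a test have answer "no" if and only if the test is negative.

*Proof.* A path from $s_r$ to $t_\tau$ has the form
$$s_r\to\mathrm{in}\to\mathrm{row}\to\mathrm{col}\to\mathrm{out}\to t_\tau.$$
Its middle edge joins this run's two gadgets, so it was inserted by this run. The rows reachable from $s_r$ are the vertices $\mathrm{row}(c,x_r[c])$. The columns that reach $t_\tau$ are the vertices $\mathrm{col}(j,f,g,c,b[c],v[c])$ with $j$ selected. Such a row and column are joined exactly when they have the same $c$ and $a_j(f,g,c,x_r[c],b[c])=v[c]$. ∎

## 4. The main lemma and the proof of Theorem 1

Fix a run, a round $\tau>R/2$ and a level $i$, and let $N=\beta^i$. Define the following sets of cells.

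- $W$ is the set probed during the old window.
- $W'$ is the set probed during the middle window.
- $C\subseteq W'$ is the set probed during rounds $[\tau-N/\beta,\ \tau-1]$.
- $Q$ is the set probed by the insertions and queries of the test in round $\tau$.
- $H=\big(Q\cap(W\cup W')\big)\setminus C$.

**Lemma 3 (main lemma).** Under the hard distribution,
$$K\log\gamma\ \le\ \mathbb E\left[2\log\beta\left(\frac{|W\cap W'|}{\gamma N}+2|H|\right)+\frac{2|C|}{N}+\frac{6(|W|+|W'|)}{\beta^2N}\right].$$

We prove the lemma in Section 5.

**Proof of Theorem 1.** Let $T$ be the number of probes in one run. We sum Lemma 3 over all $R\ell/2$ pairs $(\tau,i)$ and charge the terms to probes, in the manner of [FS89, PD06]. A probe in round $r$ has *age* $\alpha$ if the previous probe to the same cell occurred in round $r-\alpha$ of this run.

*The terms $|W\cap W'|/(\gamma N)$.* Charge each cell of $W\cap W'$ to its first probe in the middle window. That probe has an age $\alpha$ with $1\le\alpha\le\beta^{i+1}$.

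For fixed $i$, a probe of age $\alpha$ in round $r$ is charged only if $r-\alpha<\tau-\gamma N\le r<\tau$. This holds for at most $\min(\alpha,\gamma N)$ values of $\tau$. The total charge to the probe is therefore at most
$$\sum_{i:\ \beta^{i+1}\ge\alpha}\min(1,\alpha/\beta^i)\le1+1+\beta^{-1}+\beta^{-2}+\dots\le3.$$
These terms sum to at most $3T$.

*The terms $|H|$.* Charge each cell of $H$ to its first probe in round $\tau$. The age of that probe lies in $(\beta^{i-1},\beta^{i+1}]$, which is possible for at most two levels $i$. These terms sum to at most $2T$.

*The remaining terms.* For fixed $i$, a probe contributes to $|C|$ for at most $N/\beta$ values of $\tau$. It contributes to $|W|+|W'|$ for at most $\beta N$ values of $\tau$. So the last two terms of Lemma 3 sum to at most $8\ell T/\beta\le T$.

Combining the three estimates,
$$\tfrac12R\ell K\log\gamma\le(14\log\beta+1)\,\mathbb E T.$$
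Since $K=k\ell$ and $\log\beta=O(\log\gamma)$, each run costs $\Omega(Rk\ell^2)$ expected probes. The full sequence costs $\Omega(kRL^2\ell^2)$.

Now choose
$$\ell=\left\lfloor\frac{\log q}{15\log\beta}\right\rfloor,\qquad k=\left\lfloor\frac{n}{4RL^2}\right\rfloor.$$
For $c_1$ large enough, $1\le\ell\le w$. Since $RL^2=2\beta^{13\ell+1}$, both $4RL^2$ and $\gamma\ell RL^2$ are at most $\beta^{15\ell}\le q\le n$. Hence $k\ge1$ and $kRL^2\ge n/8$.

By (3), the sequence uses at most $n$ vertices, $n$ insertions and $q$ queries. Its expected cost is $\Omega(n\ell^2)=\Omega(n(\log q/\log w)^2)$. ∎

## 5. Proof of the main lemma

Condition on all operations before the old window, and let $M_0$ be the memory at that time. We prove the lemma under every such conditioning.

Let $h$ be the list of inputs (vectors, table entries and tests) of the old window. Let $u$ be the corresponding list for the middle window, and let $y$ be the test in round $\tau$. The operations of each interval are determined by that interval's own inputs.

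Every triple $(h,u,y)$ gives a legal execution, even if its tests are not negative. Thus $W$ is a function of $h$, the sets $W'$ and $C$ are functions of $(h,u)$, and $Q$ is a function of $(h,u,y)$. Partition $H$ into
$$H_1=(Q\cap W)\setminus W',\qquad H_2=(Q\cap W')\setminus C.$$

We write $\mathbb E$ for expectation under the hard distribution and $\operatorname{avg}$ for a **uniform** average. The notation $\operatorname{avg}_{y|\sigma}$ means the uniform average over tests with $\sigma_i(z)=\sigma$.

For $S\subseteq W$, $S'\subseteq W'\setminus C$ and $\sigma\in[N]$, define
$$F_\sigma(h,u,S,S')=\operatorname{avg}_{y|\sigma}\mathbf 1\big[y\text{ is negative},\ H_1\subseteq S,\ H_2\subseteq S'\big],$$
$$G(h,S)=\operatorname{avg}_u\left[\mathbf 1[W\cap W'\subseteq S]\max_{S'\subseteq W'\setminus C}\Big(2^{-|S'|-|C|}\prod_{\sigma=1}^NF_\sigma\Big)^{2\gamma}\right],$$
$$\Gamma(h)=\max_{S\subseteq W}\,2^{-|S|}\,G(h,S).$$

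The sets $S$ and $S'$ play the role of cell samples, and $\Gamma$ is large when small samples support many executions. We bound $\mathbb E\Gamma$ from above using correctness, and from below in terms of the number of probes.

### 5.1 The upper bound

**Lemma 4.** $\mathbb E\,\Gamma\le4\Delta$, where $\Delta=(16\gamma)^{-\gamma NK}$.

*Proof.* A *patch* $Z$ is a partial function from addresses to cell contents. Write $|Z|$ for the size of its domain, and $M[Z]$ for the memory $M$ overwritten by $Z$. Since $\gamma=3w$, summing over all patches gives
$$\sum_Z2^{-\gamma|Z|}=(1+2^{w-\gamma})^{2^w}\le\exp(2^{-w})\le2.\tag{4}$$

**Step 1: correctness of a simulation is a pairwise condition.** Let $Z,Z'$ be arbitrary patches. Let $\widetilde W$ be the set of cells probed when the operations of $u$ are run from $M_0[Z]$. Let $\widetilde Q$ be the set probed when the test $y$ is run from $M_0[Z][Z']$. Define
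$$\phi(h,y)=\mathbf 1\big[\widetilde Q\cap W\subseteq\operatorname{dom}Z\big],$$
$$\psi(u,y)=\mathbf 1\big[\widetilde Q\cap\widetilde W\subseteq\operatorname{dom}Z'\text{, and all queries of the simulated test answer no}\big].$$
For fixed patches, $\phi$ does not depend on $u$, and $\psi$ does not depend on $h$.

Now take $h,u,S,S'$ with $W\cap W'\subseteq S\subseteq W$ and $S'\subseteq W'\setminus C$. Let $Z$ hold the true contents of $S$ at the end of the old window. This patch depends only on $(h,S)$. Let $Z'$ hold the true contents of $S'\cup C$ at the end of the middle window. We claim that, for these patches and every $y$,
$$\phi(h,y)\,\psi(u,y)=\mathbf 1\big[y\text{ is negative},\ H_1\subseteq S,\ H_2\subseteq S'\big].\tag{5}$$

The memory $M_0[Z]$ agrees with the true memory after the old window outside $W\setminus S$. The true execution of $u$ avoids $W\setminus S$. So the simulated execution of $u$ is identical to it, and $\widetilde W=W'$.

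Similarly, $M_0[Z][Z']$ agrees with the true memory before the test outside
$$\mathrm{Bad}=(W\setminus S)\cup\big(W'\setminus(S'\cup C)\big).$$
The true and simulated tests therefore coincide up to and including the address of their first probe into $\mathrm{Bad}$. Hence $\widetilde Q$ avoids $\mathrm{Bad}$ if and only if $Q$ does, and in that case their answers agree.

The two containments in $\phi\psi$ say that $\widetilde Q$ avoids $\mathrm{Bad}$. Because $W\cap W'\subseteq S$, the two containments on the right of (5) say that $Q$ avoids $\mathrm{Bad}$. Together with Fact C, this proves (5).

**Step 2: insert a mean-zero function.** Let $a^\sigma$ and $x^{\sigma,g}$, $g\in[\gamma]$, be the table and vectors selected at level $i$ when $\sigma_i(z)=\sigma$. By Fact A, the tables are part of $h$ and the vectors are part of $u$. For $f\in[\gamma]$, define the array
$$A_f(\sigma,g,c,\xi,\eta)=a^\sigma(f,g,c,\xi,\eta).$$
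Under the hard distribution, all entries of $A_1,\dots,A_\gamma$ are independent and uniform in $[D]$.

For an array $A$ of this shape and $y=(z,b,v)$, put
$$\chi_{\sigma,g}(A,u,y)=\prod_{c=1}^K\Big(1-D\cdot\mathbf 1\big[A(\sigma,g,c,x^{\sigma,g}[c],b[c])=v[c]\big]\Big).$$
If $y$ is negative and $\sigma_i(z)=\sigma$, then $\chi_{\sigma,g}(A_f,u,y)=1$ for all $f,g$. So, in the situation of (5) and for every $f$,
$$\Big(2^{-|S'|-|C|}\prod_\sigma F_\sigma\Big)^{2\gamma}=2^{-2\gamma|Z'|}\prod_{\sigma,g}\Big(\operatorname{avg}_{y|\sigma}\phi(h,y)\,\psi(u,y)\,\chi_{\sigma,g}(A_f,u,y)\Big)^2.$$

The right side is defined and nonnegative for all $u$ and all patches $Z'$, whether or not the simulation is correct. We may therefore drop the indicator in $G$ and replace the maximum by a sum over all patches. For the patch $Z$ determined by $(h,S)$, and for every $f$,
$$G(h,S)\le\sum_{Z'}2^{-2\gamma|Z'|}\operatorname{avg}_u\prod_{\sigma,g}\Big(\operatorname{avg}_{y|\sigma}\phi\,\psi\,\chi_{\sigma,g}(A_f,u,y)\Big)^2.\tag{6}$$

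**Step 3: remove $\phi$.** Expand the squares in (6). This introduces a list $\mathbf y$ of independent tests, two for each pair $(\sigma,g)$, each uniform subject to $\sigma_i(z)=\sigma$. Let $\Phi(h,\mathbf y)$, $\Psi(u,\mathbf y)$ and $X(A,u,\mathbf y)$ be the products of the corresponding factors $\phi$, $\psi$ and $\chi_{\sigma,g}$.

Since $\Phi\in\{0,1\}$ does not depend on $u$, the average over $u$ in (6) equals
$$\operatorname{avg}_{\mathbf y}\Big[\Phi(h,\mathbf y)\operatorname{avg}_u\Psi(u,\mathbf y)X(A_f,u,\mathbf y)\Big].$$
This is at most $\rho_{Z,Z'}(A_f)$, where
$$\rho_{Z,Z'}(A)=\operatorname{avg}_{\mathbf y}\big|\operatorname{avg}_u\Psi(u,\mathbf y)X(A,u,\mathbf y)\big|.$$
For fixed patches, $\rho_{Z,Z'}$ is a function of $A$ alone.

**Step 4: remove $\Psi$.** Fix arbitrary patches $Z,Z'$ and let $A$ be a uniform array. The function $\Psi\in\{0,1\}$ does not depend on $A$, so Cauchy–Schwarz gives
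$$\big(\mathbb E_A\,\rho_{Z,Z'}(A)\big)^2\le\operatorname{avg}_{\mathbf y}\mathbb E_A\big(\operatorname{avg}_u\Psi X\big)^2\le\operatorname{avg}_{\mathbf y,u,u'}\big|\mathbb E_A\,X(A,u,\mathbf y)X(A,u',\mathbf y)\big|.$$

The inner expectation factors over the $\gamma NK$ triples $(\sigma,g,c)$, because different triples use disjoint entries of $A$.

Fix a triple. Let $\xi,\xi'$ be the values of $x^{\sigma,g}[c]$ in $u$ and $u'$. Let $\eta,\eta'$ be the values of $b[c]$ in the two tests indexed by $(\sigma,g)$. The factor for this triple is the expectation of a product of four terms. They depend on the entries of $A(\sigma,g,c,\cdot,\cdot)$ at
$$(\xi,\eta),\quad(\xi,\eta'),\quad(\xi',\eta),\quad(\xi',\eta').$$
Each term has mean zero and absolute value at most $D$. If $\xi\ne\xi'$ and $\eta\ne\eta'$, the four terms are independent and the factor is zero. Otherwise its absolute value is at most $D^4$.

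Under the uniform choice of $\mathbf y,u,u'$, the event "$\xi=\xi'$ or $\eta=\eta'$" has probability at most $2/B$. These events are independent across triples. Hence
$$\mathbb E_A\,\rho_{Z,Z'}(A)\le(2D^4/B)^{\gamma NK/2}=\Delta.\tag{7}$$

**Step 5: sum over patches.** Put $\rho_Z=\sum_{Z'}2^{-2\gamma|Z'|}\rho_{Z,Z'}$. By (4) and (7), $\mathbb E_A\,\rho_Z(A)\le2\Delta$ for every fixed $Z$.

Steps 2 and 3 show that $G(h,S)\le\rho_Z(A_f)$ for every $f\in[\gamma]$, where $Z$ is determined by $(h,S)$ and $|Z|=|S|$. Multiply these $\gamma$ inequalities for the maximizing $S$, and bound the result by a sum over all patches:
$$\Gamma(h)^\gamma\le\sum_Z2^{-\gamma|Z|}\prod_{f=1}^\gamma\rho_Z(A_f).$$
The arrays $A_f$ are independent and uniform, so (4) gives $\mathbb E\,\Gamma^\gamma\le2(2\Delta)^\gamma$. By Jensen's inequality, $\mathbb E\,\Gamma\le4\Delta$. ∎

### 5.2 The lower bound

We use cell sampling in the following form.

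**Lemma 5.** Let $V$ be a finite set and $0<p\le1$. Let $J\subseteq V$ and $\omega\ge0$ be jointly distributed random variables. Then
$$\max_{S\subseteq V}2^{-|S|}\,\mathbb E\big[\omega\,\mathbf 1[J\subseteq S]\big]\ \ge\ 2^{-3p|V|}\,\mathbb E\big[\omega\,p^{|J|}\big].$$

*Proof.* Let $m$ be the maximum on the left. Then
$$\mathbb E[\omega p^{|J|}]\le\sum_{S\subseteq V}p^{|S|}\,\mathbb E\big[\omega\mathbf 1[J\subseteq S]\big]\le m\sum_{S\subseteq V}(2p)^{|S|}=m(1+2p)^{|V|}\le m\,2^{3p|V|}.\qquad∎$$

**Lemma 6.** Let $p=\beta^{-2}$. Then $\mathbb E\,\Gamma\ge2^{-3\gamma NK-\Lambda}$, where
$$\Lambda=\mathbb E\Big[\log(1/p)\big(|W\cap W'|+2\gamma N|H|\big)+2\gamma|C|+3p|W|+6\gamma p|W'|\Big].$$

*Proof.* Fix $(h,u)$ in the support of the hard distribution, and fix $S\subseteq W$. Independently for each $\sigma\in[N]$, draw a test $y_\sigma$ from the hard distribution conditioned on $(h,u)$ and on $\sigma_i(z)=\sigma$. These are alternative choices for the test in round $\tau$, all run from the same memory.

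Put $J_1=\bigcup_\sigma H_1(y_\sigma)$ and $J_2=\bigcup_\sigma H_2(y_\sigma)$. All the tests $y_\sigma$ are negative, so Fact B gives
$$\prod_\sigma F_\sigma\ge2^{-NK}\Pr[J_1\subseteq S,\ J_2\subseteq S'].$$
Apply Lemma 5 with $V=W'\setminus C$, $J=J_2$ and $\omega=\mathbf 1[J_1\subseteq S]$:
$$\max_{S'}\,2^{-|S'|-|C|}\prod_\sigma F_\sigma\ \ge\ 2^{-NK-|C|-3p|W'|}\;\mathbb E_{y_1,\dots,y_N}\Big[\mathbf 1[J_1\subseteq S]\;p^{\sum_\sigma|H_2(y_\sigma)|}\Big].$$

Raise both sides to the power $2\gamma$. On the right, this amounts to taking $2\gamma$ independent copies of $(y_1,\dots,y_N)$. Let $Y$ be the resulting list of $2\gamma N$ tests, and put
$$J^*=(W\cap W')\cup\bigcup_{y\in Y}H_1(y)\ \subseteq\ W.$$

The middle window contains at most $\gamma N$ tests. By Fact B, the uniform average of a nonnegative function of $u$ is at least $2^{-\gamma NK}$ times its expectation under the hard distribution given $h$. Therefore
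$$G(h,S)\ge2^{-3\gamma NK}\,\mathbb E_{u,Y\mid h}\Big[2^{-2\gamma|C|-6\gamma p|W'|}\;p^{\sum_{y\in Y}|H_2(y)|}\;\mathbf 1[J^*\subseteq S]\Big].$$

The distribution of $(u,Y)$ does not depend on $S$. Apply Lemma 5 again, now with $V=W$ and $J=J^*$:
$$\Gamma(h)\ge2^{-3\gamma NK-3p|W|}\;\mathbb E_{u,Y\mid h}\Big[2^{-2\gamma|C|-6\gamma p|W'|}\;p^{|W\cap W'|+\sum_{y\in Y}|H(y)|}\Big].$$

In the hard distribution, $\sigma_i(z)$ is uniform on $[N]$ and independent of $(h,u)$. The list $Y$ contains $2\gamma$ tests for each $\sigma$, so
$$\mathbb E\sum_{y\in Y}|H(y)|=2\gamma N\,\mathbb E|H|.$$
Take the expectation over $h$ and apply Jensen's inequality $\mathbb E\,2^{-\lambda}\ge2^{-\mathbb E\lambda}$. ∎

### 5.3 Combining the bounds

Lemmas 4 and 6 give
$$3\gamma NK+\Lambda\ \ge\ \gamma NK(\log\gamma+4)-2.$$
Since $\gamma NK\ge2$, it follows that $\Lambda\ge\gamma NK\log\gamma$. Divide by $\gamma N$, substitute $p=\beta^{-2}$, and use $3/\gamma\le6$. This is the inequality of Lemma 3, so the proof of Theorem 1 is complete. ∎

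## 6. Consequences

**Proof of Corollary 2.** Let $q=\lfloor n/t_q\rfloor$. If $q<w^{c_1}$, then (2) asserts only that $t_u=\Omega(1)$. Otherwise, Theorem 1 gives
$$2nt_u\ \ge\ nt_u+qt_q\ \ge\ c_0\,n(\log q/\log w)^2.\qquad∎$$

Standard reductions (compare [Pat10, AV14]) transfer the bound to other problems.

**Corollary 7.** The bound (2) holds for Las Vegas data structures for each of the following.

1. Distances in an unweighted undirected graph, approximated within any factor less than $7/5$, under insertions, with amortized times.
2. Reachability between two fixed vertices, existence of a directed cycle, and existence of a perfect matching in a bipartite graph, under insertions and deletions, with amortized times.
3. The problems of item 2 under insertions only, when $t_u$ and $t_q$ bound the expected cost of each individual operation.

*Proof.* The proof of Theorem 1 uses correctness only on the sequences of Section 3.2, so it suffices to simulate those.

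For item 1, ignore the edge directions. Edges join consecutive layers, so the distance between a queried pair is $5$ if there is a directed path and at least $7$ otherwise.

For item 2, replace each query $(s,t)$ by at most two temporary insertions, one query, and the corresponding deletions.

- For fixed vertices $s^*,t^*$, insert $s^*\to s$ and $t\to t^*$.
- For cycle detection, insert $t\to s$.
- For matching, represent each vertex $r$ by an edge $\{r^-,r^+\}$ and each arc $r_1\to r_2$ by an edge $\{r_1^+,r_2^-\}$. Add two vertices $s^*,t^*$. To answer $(s,t)$, insert $\{s^*,s^-\}$ and $\{t^+,t^*\}$. The matching formed by the edges $\{r^-,r^+\}$ misses only $s^*$ and $t^*$. It has an augmenting path exactly when $s$ reaches $t$.

Each simulation uses at most $2n+2$ vertices and costs $O(nt_u+qt_q)$ expected probes. The calculation in Corollary 2 then applies.

For item 3, undo the temporary insertions and the query by restoring the cells they overwrote. This at most doubles their cost. ∎

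Two questions remain open: whether Theorem 1 holds for data structures with constant error probability, and whether the threshold $(\log n/\log\log n)^2$ can be raised.
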